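\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Schinzel's Hypothesis for a Smooth Conic and Any Number of Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an absolutely irreducible quadratic polynomial in two variables and any number of linear polynomials are simultaneously prime infinitely often, provided that there is no local obstruction and that the leading form of their product is squarefree. The proof combines rational rotations of a conic, Gowers uniformity of the primes, and the half-dimensional sieve with switching. As an application, every large integer coprime to $6$ is a sum of three primes $p_1,p_2,p_3$ for which $p_1p_2+p_2p_3+p_3p_1$ is also prime.
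\end{abstract}

\section{Introduction}
This paper is concerned with simultaneous prime values of polynomials in two variables. Schinzel's Hypothesis predicts that irreducible polynomials take such values infinitely often, unless a congruence or a sign prevents it. For a single quadratic polynomial that depends essentially on both variables, this was proved by Iwaniec \cite{iw74} in 1974. For linear polynomials, no two of them parallel, it is a theorem of Green, Tao, and Ziegler \cite{gt,gtz}.

The study of systems containing both kinds of polynomials goes back to Fouvry and Iwaniec \cite{foi}, who treated $x^2+y^2$ together with $y$. Lam, Schindler, and Xiao \cite{lsx} allowed any definite form together with one linear form. Green and Sawhney \cite{gs} made $x^2+ny^2$, $x$, and $y$ prime at once, and Achenjang and Woo \cite{aw} recently extended this to any number of linear polynomials. In all four papers the quadratic polynomial is essentially a norm from an imaginary quadratic field, so that its zero set is a pair of conjugate lines. A general quadratic polynomial is absolutely irreducible and defines a smooth conic. This is the case that we settle.

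\begin{theorem}\label{main}
Let $P\in\Z[x,y]$ be an absolutely irreducible polynomial of degree two with quadratic part $Q$. Let $L_1,\dots,L_t\in\Z[x,y]$, $t\geq1$, be polynomials of degree one with linear parts $L_1^0,\dots,L_t^0$. Assume the following.
\begin{enumerate}[I.]
\item The form $QL_1^0\cdots L_t^0$ has no repeated factor.
\item No prime divides all values of $PL_1\cdots L_t$ on $\Z^2$.
\item There is a point of $\R^2$ at which $Q,L_1^0,\dots,L_t^0$ are all positive.
\end{enumerate}
Then for all large $X$ there are at least $X^2\exp(-(\log\log X)^{18})$ points of $\Z^2\cap[-X,X]^2$ at which $P,L_1,\dots,L_t$ are all prime.
\end{theorem}

The form $Q$ may be definite, indefinite, or a product of two rational linear forms. For example, the theorem applies to each of the systems
\begin{align*}
x,\quad y,\quad x+y+1,\quad x^2+y^2+3 \qquad\text{and}\qquad x,\quad y,\quad x^2-y^2+1.
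\end{align*}
Condition I.\ takes the place of finite complexity in \cite{gt}. It rules out systems that contain the twin prime problem, the system $x,y,xy+2$, and parabolas.

For a norm form one detects primes by Type I and II sums. The Type II sums are accessible because a factorisation of the value lifts to a factorisation in the quadratic field, and the $L_i$ then become bilinear in the factors. A polynomial as in Theorem \ref{main} is a multiple of a norm plus a nonzero constant. Its factorisations have no such lift, and this argument cannot start.

We instead make $P$ prime first and the $L_i$ afterwards, by moving along the conic on which $P$ is constant. The device for this is due to Green and Peluse \cite{gp}, in their paper on sums of four squares of primes. If $x^2+y^2$ is divisible by a product of $k$ split primes, then $2^k$ rational rotations keep the point $(x,y)$ integral, and an average over these rotations is controlled by a Gowers norm. They report that a related proof was found by Ding, Li, Liu, Sun, and Zhao. A product of many split primes is also used, together with the half-dimensional sieve, by Sun \cite{sun}. The points found in this way are atypical, and the method does not yield the conjectured asymptotic formula. It is, however, uniform in the lower order coefficients, which gives the following refinement of Vinogradov's theorem.

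\begin{theorem}\label{gold}
Every sufficiently large $n$ with $(n,6)=1$ is a sum of three primes $p_1,p_2,p_3$ such that $p_1p_2+p_2p_3+p_3p_1$ is prime.
\end{theorem}

The proof has three steps.
\begin{enumerate}
\item We construct $2^k$ rotations that are close to the identity at the real place and at the bad primes, and are equidistributed modulo all other small integers.
\item We show that almost every point to which they apply can be rotated to one at which all $L_i$ are prime.
\item We show that the points at which $P$ is prime outnumber the exceptions of step 2.
\end{enumerate}
Because of step 1, the small primes in step 2 can be sieved on each orbit separately. So we never have to count points with conditions on both $P$ and the $L_i$, and no singular series is needed. In return, step 3 has to produce points in a prescribed residue class and a prescribed real region, since the rotations change neither. If $Q$ is irreducible, we find the values of $P$ by Iwaniec's combination of the half-dimensional sieve with switching \cite{iw72,iw76}. We then correct the ray class and the direction by conjugating a prime ideal factor, an idea that goes back to Bredihin and Linnik \cite{bl}. If $Q$ is reducible, we need shifted primes with a divisor near their square root, just outside the Bombieri--Vinogradov range. We obtain this divisor by regrouping prime factors.

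\subsection{Outline and Notation}
Both theorems follow from one uniform statement. The centre of $P$ is the point at which its gradient vanishes.

\begin{theorem}\label{unif}
Fix $\eta>0$, an integral binary quadratic form $Q$, and integral linear forms $L_1^0,\dots,L_t^0$, $t\geq 1$, whose product $QL_1^0\cdots L_t^0$ is nonzero and has no repeated factor. Let $X$ be large in terms of these data. Let $P,L_1,\dots,L_t\in\Z[x,y]$ have these leading forms. Assume that $P$ does not vanish at its centre, that no prime divides all values of $PL_1\cdots L_t$, and that
\begin{align*}
\eta X^2\leq P\leq X^2/\eta,\qquad \eta X\leq L_i\leq X/\eta\qquad\text{on }[0,X]^2.
\end{align*}
Then $P,L_1,\dots,L_t$ are all prime for at least $X^2\exp(-(\log\log X)^{17})$ integer points of $[0,X]^2$.
\end{theorem}

Until the last section we assume the hypotheses of Theorem \ref{unif}. A quantity is \emph{fixed} if it depends only on $\eta$, $Q$, and the $L_i^0$. Implied constants are fixed, and so is $c>0$, which may change between occurrences. The letters $p$ and $\ell$ denote primes, $[n]=\{1,\dots,n\}$, and $\E$ denotes an average. We put
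\begin{align*}
\LL=\log X,\qquad \lambda=\log\log X,\qquad z=\exp(\lambda^4),\qquad H=\lceil X/\eta\rceil .
\end{align*}

Let $\Delta\neq0$ be the discriminant of $Q$, let $K=\Q[T]/(T^2-\Delta)$, and write $\sqrt\Delta$ for the class of $T$. Thus $K$ is a quadratic field or $\Q\times\Q$. We denote its maximal order by $\OO$, conjugation by a bar, and norm and trace by $\Nm$ and $\Tr$. On $K_\R=K\otimes\R$ we let $|\cdot|$ be the maximum norm with respect to a fixed $\Z$-basis of $\OO$.

\begin{lemma}\label{normal}
There is an affine identification of $\Q^2$ with $K$ under which
\begin{align}\label{PL}
P(\xi)=\frac{A\Nm\xi+B}{C},\qquad L_i(\xi)=\frac{\Tr(\mu_i\xi)+b_i}{C}.
\end{align}
Here the integers $A\neq0$, $C\geq1$ and the $\mu_i\in\OO$ are fixed, $\Nm\mu_i\neq0$, and $\mu_i/\mu_j\notin\Q$ for $i\neq j$. The $b_i$ and $B$ are integers, and $0<|B|\ll X^2$.

Furthermore there are a fixed $\epsilon>0$, a fixed positive integer $q$, and $\xi_0\in\OO$, $\zeta\in K_\R$ with the following properties.
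\begin{enumerate}[i.]
\item The integer $q$ is divisible by $4C$, by all $p\leq 100t$, and by all $p\mid A\Delta\prod_i\Nm\mu_i$.
\item We have $|\xi_0|\ll1$ and $\Nm\xi_0\neq0$. Every $\xi\in\xi_0+q\OO$ corresponds to an integer point at which $PL_1\cdots L_t$ is coprime to $q$.
\item We have $|\zeta|\ll1$ and $|\Nm\zeta|\gg1$. Every $\xi\in K_\R$ with $|\xi-X\zeta|\leq2\epsilon X$ corresponds to a point of $[0,X]^2$.
\end{enumerate}
\end{lemma}

We shall choose an integer $k$ with $\lambda^5\leq k\leq2\lambda^{12}$ and construct elements $\alpha_S\in\OO$, indexed by the subsets $S\subset[k]$, such that
\begin{align}\label{alpha}
\Nm\alpha_S=D,\qquad \alpha_S\equiv1\ (q),\qquad \alpha_S=\sqrt D\,(1+o(1)),\qquad \lambda^4\leq\log D\ll k\lambda^4 .
\end{align}
Set
\begin{align*}
U=X/\sqrt D,\qquad \Omega=\{u\in\xi_0+q\OO: |u-U\zeta|\leq\epsilon U\},
\end{align*}
so that $|\Omega|\asymp U^2$. For $u\in\Omega$, parts ii.\ and iii.\ of Lemma \ref{normal} apply to every $\alpha_Su$, and $P(\alpha_Su)$ does not depend on $S$. We call $u$ \emph{primitive} if $u\notin p\OO$ for all $p\nmid q$. Steps 2 and 3 take the following form.

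\begin{prop}\label{lin}
For all but $O(U^2z^{-1/3})$ primitive $u\in\Omega$ there is an $S\subset[k]$ such that $L_1(\alpha_Su),\dots,L_t(\alpha_Su)$ are all prime.
\end{prop}

\begin{prop}\label{quad}
There are at least $U^2\exp(-\lambda^3)$ primitive $u\in\Omega$ for which $(AD\Nm u+B)/C$ is prime.
\end{prop}

Section \ref{s2} proves Lemma \ref{normal} and collects what we need on sieves, primes in progressions, and Gowers norms. In section \ref{s3} we construct the $\alpha_S$. Propositions \ref{lin} and \ref{quad} are proved in sections \ref{s4} and \ref{s5}, which are independent of each other. The three theorems are deduced in section \ref{s6}.

\section{Preliminary Results}\label{s2}
\subsection{The Normal Form}
\begin{proof}[Proof of Lemma \ref{normal}]
Completing the square gives a linear isomorphism $\iota:\Q^2\to K$ such that $Q$ is a rational multiple of $\Nm\circ\,\iota$. We scale it so that $\iota(\Delta^{-1}\Z^2)\subset\OO$. The centre $\mathbf x_0$ of $P$ lies in $\Delta^{-1}\Z^2$, and $P(\mathbf x)=Q(\mathbf x-\mathbf x_0)+P(\mathbf x_0)$. We identify $\mathbf x$ with $\xi=\iota(\mathbf x-\mathbf x_0)$, which maps $\Z^2$ into $\OO$.

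For a sufficiently divisible fixed $C$ we have $C\iota^{-1}(\OO)\subset\Z^2$, and \eqref{PL} holds with $A\in\Z$ and $\mu_i\in\OO$. Evaluating at an integer point shows that $B$ and the $b_i$ are integers. The statements on the $\mu_i$ say that no $L_i^0$ divides $Q$ or another $L_j^0$. Since $P\ll X^2$ on $[0,X]^2$, its linear coefficients are $O(X)$ and its constant term is $O(X^2)$. So $\mathbf x_0=O(X)$ and $0\neq B=CP(\mathbf x_0)\ll X^2$.

Let $q_0$ be the product of the primes that are at most $100t$ or divide $AC\Delta\prod_i\Nm\mu_i$, and let $q=4Cq_0$. By the Chinese Remainder Theorem there is an integer point $\mathbf x_1$ at which $PL_1\cdots L_t$ is coprime to $q$. Let $\xi_1$ be its image. Every $\xi\equiv\xi_1\ (q)$ corresponds to an integer point congruent to $\mathbf x_1$ modulo $q_0$. We take for $\xi_0$ a bounded representative of this class with nonzero norm.

Finally, the image of $[0,X]^2$ is $X\Pi$, where $\Pi$ is a translate of a fixed parallelogram by a bounded vector. So $\Pi$ contains a ball of fixed radius on which $|\Nm|\gg1$. We let $\zeta$ be its centre.
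\end{proof}

\subsection{Sieves and Primes in Progressions}
Let $\cA$ be a finite sequence of integers and $\mathcal P$ a set of primes. For squarefree $d$ composed of primes $p\leq y$ from $\mathcal P$, write the number of terms divisible by $d$ as $\rho(d)W+R_d$, with $\rho$ multiplicative. Let $\mathcal S(\cA,y)$ count the terms divisible by none of these primes, and let $V(y)$ be the product of $1-\rho(p)$ over them. We use the fundamental lemma \cite[Lemma 6.8]{cri} and the half-dimensional sieve, see \cite{iw76} or \cite[Chapters 11 and 14]{cri}.

\begin{lemma}\label{sieve}
Assume that $0\leq\rho(p)\leq\min\{\kappa/p,1/2\}$.
\begin{enumerate}[i.]
\item If $s$ is large in terms of $\kappa$, then
\begin{align*}
\mathcal S(\cA,y)=WV(y)\bigl(1+O_\kappa(e^{-s})\bigr)+O\Bigl(\sum_{d\leq y^s}|R_d|\Bigr).
\end{align*}
\item Suppose that $\prod_{v<p\leq v'}(1-\rho(p))^{-1}\leq(\log v'/\log v)^{1/2}(1+O(1/\log v))$ for $2\leq v<v'$, where $p\in\mathcal P$. Then for $1\leq s\leq2$, as $y\to\infty$,
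\begin{align*}
\mathcal S(\cA,y)\geq WV(y)\bigl(f(s)-o(1)\bigr)-\sum_{d\leq y^s}|R_d|,
\end{align*}
where $f(s)=\sqrt{e^\gamma/(\pi s)}\int_1^s(v(v-1))^{-1/2}dv\gg\sqrt{s-1}$.
\end{enumerate}
\end{lemma}

We also need the standard upper bound for prime pairs that follows from part i. For any nonzero integer $b$ and $T\geq2$,
\begin{align}\label{pairs}
\#\Bigl\{\ell\leq T: \frac{b\ell+B}{C}\text{ is a prime exceeding }T\Bigr\}\ll\frac{T}{(\log T)^2}\prod_{p\mid bB}\Bigl(1+\frac1p\Bigr).
\end{align}
Let $\mathcal E(d)$ be the maximum of $|\pi(y;d,b)-\operatorname{li}(y)/\varphi(d)|$ over $2\leq y\leq X^2/\eta$ and $(b,d)=1$.

\begin{lemma}\label{bv}
There is an integer $r$ with $\LL^{10}\leq r\leq X$ such that for every fixed $\delta>0$
\begin{align*}
\sum_{\substack{d\leq X^{1-\delta}\\ r\nmid d}}\mathcal E(d)\ll X^2\exp(-c\sqrt\LL).
\end{align*}
\end{lemma}
\begin{proof}
This is the Bombieri--Vinogradov theorem with the exceptional character left out. In the proof in \cite[Chapter 28]{dav}, one treats the conductors up to $\exp(c\sqrt\LL)$ by \cite[Chapter 20]{dav}. By Page's theorem this gives the stated saving for all primitive characters, except possibly one whose $L$-function has a real zero exceeding $1-c/\sqrt\LL$. Let $r$ be its conductor. This character induces none modulo $d$ if $r\nmid d$, and $r\geq\LL^{10}$ by Siegel's theorem. If there is no such character, any $r$ will do.
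\end{proof}

\subsection{Gowers Norms}
We use the normalised Gowers norms $\|\cdot\|_{U^j[H]}$ of \cite[Appendix B]{gt} and abbreviate $\|f\|=\|f\|_{U^{2t}[H]}$. Let $\vartheta(n)=\log n$ if $n$ is prime and $\vartheta(n)=0$ otherwise. Put
\begin{align*}
\Lambda_y(n)=\prod_{p\leq y}\frac{p}{p-1}1_{p\nmid n},\qquad w=\exp\bigl((\log H)^{1/10}\bigr).
\end{align*}
For a small absolute constant $c_0$, there is at most one real primitive character $\chi_*$ of conductor $r_*\leq w$ whose $L$-function has a real zero $\beta>1-c_0/\log w$. We set $\Lambda_*(n)=\Lambda_w(n)(1-\chi_*(n)n^{\beta-1})$ if it exists, and $\Lambda_*=\Lambda_w$ otherwise. For the von Mangoldt function $\Lambda$ we have
\begin{align}\label{leng}
\|\Lambda-\Lambda_*\|\ll\exp(-\LL^c).
\end{align}
This is due to Leng \cite{leng} and rests on the inverse theorem of Leng, Sah, and Sawhney \cite{lss}. It is stated in \cite[Proposition 4.6]{mtw}. If $\chi_*$ exists, then by Tao and Ter\"av\"ainen \cite[Theorem 2.5]{tt}
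\begin{align}\label{siegel}
\|\Lambda_*-\Lambda_w\|\ll r_*^{-c}.
\end{align}
We now choose $k$ in such a way that an exceptional character does no harm.

\begin{lemma}\label{model}
There are an integer $k\in[\lambda^5,2\lambda^{12}]$ and a function $\Lambda^\sharp:[H]\to\R$ such that $\|\vartheta-\Lambda^\sharp\|\leq\exp(-k^2)$, $0\leq\Lambda^\sharp\leq2\Lambda_w$, and
\begin{align*}
\Lambda^\sharp(n)\geq2^{-k/(4t)}\Lambda_w(n)\qquad(2\leq n\leq H).
\end{align*}
\end{lemma}
\begin{proof}
The function $\Lambda-\vartheta$ is $O(\LL)$ and is supported on $O(\sqrt H)$ integers, so \eqref{leng} also holds for $\vartheta$. If $\chi_*$ does not exist or $r_*>\exp(\lambda^{11})$, we take $k=\lceil\lambda^5\rceil$ and $\Lambda^\sharp=\Lambda_w$, using \eqref{siegel} in the latter case. Otherwise we take $k=\lceil\lambda^{12}\rceil$ and $\Lambda^\sharp=\Lambda_*$. For $n\geq2$ we then have
\begin{align*}
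1-\chi_*(n)n^{\beta-1}\geq1-2^{\beta-1}\gg1-\beta\gg r_*^{-1}\geq\exp(-\lambda^{11})
\end{align*}
by \cite[Chapter 14]{dav}, which suffices.
\end{proof}

The next lemma is a generalised von Neumann inequality, in the form used for four linear forms in \cite[Section 2]{gp}.

\begin{lemma}\label{gvn}
Let $\psi_1,\dots,\psi_{2t}\in\Z[x,y]$ have degree one and pairwise non-proportional linear parts with coefficients of size at most $\sqrt{H/2}$. Let $\mathcal B\subset\Z^2$ be a box with sides at most $H$ that each $\psi_i$ maps into $[H]$. For $1$-bounded functions $f_i$ on $[H]$ we have
\begin{align*}
\sum_{\mathbf v\in\mathcal B}\prod_{i=1}^{2t}f_i(\psi_i(\mathbf v))\ll H^2\LL^2\min_i\|f_i\|.
\end{align*}
\end{lemma}
\begin{proof}
Take a prime $p\in(4^tH,2\cdot4^tH]$ and extend the $f_i$ by zero to $\mathbb F_p$. The linear parts remain pairwise non-proportional modulo $p$. The Fourier coefficients of $1_{\mathcal B}$ on $\mathbb F_p^2$ have absolute sum $O(\LL^2)$. Every character of $\mathbb F_p^2$ is a product of linear phases in $\psi_1$ and $\psi_2$, and absorbing these into $f_1$ and $f_2$ does not change their Gowers norms. This leaves complete averages over $\mathbb F_p^2$ for a system of Cauchy--Schwarz complexity at most $2t-2$. By \cite[Theorem 2.3]{gw}, each is at most $\|f_i\|_{U^{2t}(\mathbb F_p)}\leq\|f_i\|$ in absolute value, for every $i$.
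\end{proof}

\section{The Rotations}\label{s3}
Let $s$ be a large fixed number and put $Z=z^s$, $Y=Z^3$, and $\omega=q\sqrt\Delta\in\OO$. Let $\chi$ be the quadratic character of $K$, with $\chi=1$ if $K=\Q\times\Q$. We write $\mathcal D$ for the set of squarefree $d\leq Z$ composed of primes $p\leq z$ with $p\nmid q$. For $d\in\mathcal D$ let
\begin{align*}
G_d=\{g\in\OO/d\OO:\Nm g=1\}.
\end{align*}
This is the product of the groups $G_p$ for $p\mid d$, and $|G_p|=p-\chi(p)$. We choose the rotations at random, in the manner of Erd\H os and R\'enyi \cite{er}.

\begin{lemma}\label{rot}
There are integers $a_1,\dots,a_k\in(Y,2Y]$, all congruent to $1$ modulo $q$, such that the elements $\alpha_j=a_j+\omega$ have the following properties.
\begin{enumerate}[i.]
\item The norms $\Nm\alpha_j$ are pairwise coprime, are coprime to $Br$, and have no prime factor up to $z$.
\item For $d\in\mathcal D$ and $g\in G_d$, the number of $S\subset[k]$ with $\prod_{j\in S}\alpha_j/\overline{\alpha_j}\equiv g\ (d)$ is $2^k\bigl(|G_d|^{-1}+O(Z^{-4})\bigr)$.
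\end{enumerate}
\end{lemma}
\begin{proof}
Choose the $a_j$ independently and uniformly among those $a\in(Y,2Y]$, $a\equiv1\ (q)$, for which $a^2-q^2\Delta$ has no prime factor up to $z$. By Lemma \ref{sieve}.i there are $\gg Y(\log z)^{-2}$ such $a$. So a given $p>z$ divides $\Nm\alpha_j$ with probability $O((\log z)^2/z)$. The integer $Br$ has $O(\LL)$ prime factors, and each $\Nm\alpha_j$ has $O(1)$. Hence i.\ fails with probability $O((k\LL+k^2)(\log z)^2/z)=o(1)$.

Let $d\in\mathcal D$, and call a class $a\ (d)$ admissible if $(a^2-q^2\Delta,d)=1$. We apply Lemma \ref{sieve}.i within one such class, sifting by the primes $p\leq z$ that do not divide $qd$. The main term is $\gg Z^2(\log z)^{-2}$ and does not depend on the class, while the remainders total $O(Z\log Z)$. If $s$ is large enough, $a_j$ is therefore uniformly distributed on the admissible classes up to a relative error of at most $1/10$.

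For $p\mid d$, the map $a\mapsto(a+\omega)/(a-\omega)$ is injective on the $p-1-\chi(p)$ admissible classes and omits $1$, because $2\omega$ is a unit modulo $p$. So it is a bijection onto $G_p\setminus\{1\}$. A nontrivial character of $G_p$ has mean $-1/(|G_p|-1)$ on this set, and $p>100$. It follows that $|\E\,\psi(\alpha_j/\overline{\alpha_j})|\leq1/5$ for every nontrivial character $\psi$ of $G_d$. By independence,
\begin{align*}
\E\prod_{j=1}^k\Bigl|\frac{1+\psi(\alpha_j/\overline{\alpha_j})}{2}\Bigr|^2\leq(3/5)^k .
\end{align*}
There are at most $Z^3$ pairs $(d,\psi)$, and $Z^{11}(3/5)^k=o(1)$ since $k\geq\lambda^5$. By Markov's inequality, with probability $1-o(1)$ all these products are at most $Z^{-8}$. Orthogonality of characters then gives ii.
\end{proof}

We now define
\begin{align*}
\alpha_S=\prod_{j\in S}\alpha_j\prod_{j\notin S}\overline{\alpha_j},\qquad D=\prod_{j=1}^k\Nm\alpha_j .
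\end{align*}
As $\alpha_j=(\Nm\alpha_j)^{1/2}(1+O(1/Y))$, the properties \eqref{alpha} hold. Note also that $D\equiv1\ (q)$, that $D$ has $O(k)$ prime factors, and that $\chi(p)=1$ for each of them.

\begin{lemma}\label{forms}
The linear forms $u\mapsto\Tr(\mu_i\alpha_Su)$ on $\OO$, for $i\in[t]$ and $S\subset[k]$, are pairwise non-proportional. None of them vanishes identically modulo a prime $p\nmid q$.
\end{lemma}
\begin{proof}
Let $p\mid\Nm\alpha_j$. Modulo $p$, the element $\alpha_j-\overline{\alpha_j}=2\omega$ is a unit, and so are $\alpha_{j'}$ and $\overline{\alpha_{j'}}$ for $j'\neq j$. In particular $\alpha_j$ and $\overline{\alpha_j}$ are nonzero modulo $p$, and hence so is $\alpha_S$. Thus $\mu_i\alpha_S\notin p\OO$ for all $p\nmid q$. The trace form is nondegenerate modulo such $p$, which gives the second claim.

The $\alpha_S$ are distinct. Otherwise, for some $j$ and $p\mid\Nm\alpha_j$, the element $\alpha_j$ would be a multiple of the non-unit $\overline{\alpha_j}$ modulo $p$, and so would $2\omega$.

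Two of the forms are proportional only if $\mu_i\alpha_S/(\mu_{i'}\alpha_{S'})\in\Q$. For $i\neq i'$ this is impossible, since the quotient is within $o(1)$ of the fixed element $\mu_i/\mu_{i'}\in K_\R\setminus\R$. For $i=i'$ the quotient would be a rational number of norm $1$ close to $1$, which forces $S=S'$.
\end{proof}

\section{The Linear Polynomials}\label{s4}
In this section we prove Proposition \ref{lin}. For $f:[H]\to\R$ and $u\in\Omega$ we write
\begin{align*}
\Phi_f(S,u)=\prod_{i=1}^tf\bigl(L_i(\alpha_Su)\bigr),\qquad \mathcal R_f(u)=\E_{S\subset[k]}\Phi_f(S,u).
\end{align*}
We have to show that $\mathcal R_\vartheta(u)>0$ for almost all primitive $u$. We start with $\Lambda_z$ and pass in turn to $\Lambda_w$, $\Lambda^\sharp$, and $\vartheta$.

If we write $u=\xi_0+q\mathbf v$ in coordinates, then $\Omega$ becomes a box in $\Z^2$ with sides $\asymp U$. The $L_i(\alpha_Su)$ become integer polynomials of degree one in $\mathbf v$, whose linear parts have coefficients $O(\sqrt D)$.

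\subsection{The Sieve Models}
\begin{lemma}\label{small}
Every primitive $u\in\Omega$ satisfies $\mathcal R_{\Lambda_z}(u)\gg(\log z)^{-2t}$.
\end{lemma}
\begin{proof}
We sift the $2^k$ integers $\prod_iL_i(\alpha_Su)$ by the primes $p\leq z$. They are coprime to $q$, so let $p\nmid q$. We have $\alpha_Su=g_Sv$, where $g_S=\prod_{j\in S}\alpha_j/\overline{\alpha_j}$ and $v=\alpha_\emptyset u$. Since $u$ is primitive, $\mu_iv\notin p\OO$.

Over $\mathbb F_{p^2}$ the algebra $\OO/p\OO$ splits. An element $g\in G_p$ becomes $(g_1,g_1^{-1})$, and $\mu_iv$ becomes some $(v_1,v_2)\neq(0,0)$. The congruence $\Tr(\mu_igv)+b_i\equiv0\ (p)$ reads
\begin{align*}
v_1g_1^2+b_ig_1+v_2=0,
\end{align*}
and so has at most two solutions. The proportion $\rho(p)$ of $G_p$ on which one of these $t$ congruences holds is therefore at most $2t/(p-1)$.

By Lemma \ref{rot}.ii we can take $W=2^k$ and $R_d\ll2^kdZ^{-4}$ for $d\in\mathcal D$. These remainders total $O(2^kZ^{-2})$. If $s$ is large enough, Lemma \ref{sieve}.i leaves $\gg2^k(\log z)^{-2t}$ sets $S$. For each of them $\Phi_{\Lambda_z}(S,u)\geq1$.
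\end{proof}

\begin{lemma}\label{medium}
We have $\E_{u\in\Omega}\bigl(\mathcal R_{\Lambda_w}(u)-\mathcal R_{\Lambda_z}(u)\bigr)^2\ll z^{-1/2}$.
\end{lemma}
\begin{proof}
We expand the square into an average over pairs $S,S'$. The terms with $S=S'$ contribute $O(2^{-k}\LL^{2t})$, which is acceptable. For $S\neq S'$ and $y,y'\in\{z,w\}$ we claim that
\begin{align}\label{corr}
\E_{u\in\Omega}\Phi_{\Lambda_y}(S,u)\Phi_{\Lambda_{y'}}(S',u)=\prod_{p\leq w}\beta_p+O(z^{-1}).
\end{align}
To define $\beta_p$, call the polynomials $L_i(\alpha_Su)$ active if $p\leq y$, and the $L_i(\alpha_{S'}u)$ active if $p\leq y'$. If $j$ polynomials are active, then $\beta_p$ is $(1-1/p)^{-j}$ times the proportion of $\mathbf v$ modulo $p$ at which none of them vanishes.

To prove \eqref{corr}, note that no point is sifted by a prime $p\mid q$. For $p\nmid q$ the sifted proportion is at most $2t/p$ by Lemma \ref{forms}. Each class modulo $d\leq U$ contains $|\Omega|/d^2+O(U/d)$ points $\mathbf v$, so $R_d\ll dU$. We apply Lemma \ref{sieve}.i with level $U^{1/4}$. As $\log U/\log w\gg\LL^{9/10}$, this gives \eqref{corr}.

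For $p\leq z$ the factor $\beta_p$ does not depend on $y,y'$, and $\prod_{p\leq z}\beta_p\ll(\log z)^{2t}$. For $p>z$ we always have $\beta_p=1+O(1/p)$. Inclusion-exclusion improves this to $1+O(1/p^2)$, unless $p$ divides the determinant of two of the $2t$ linear parts. By Lemma \ref{forms} these determinants are nonzero integers of size $O(D)$, so there are $O(\log D)$ such primes. Hence
\begin{align*}
\prod_{z<p\leq w}\beta_p=1+O\Bigl(\frac{\log D}{z}\Bigr).
\end{align*}
The four averages \eqref{corr} thus agree up to $O(z^{-1/2})$. Two of them occur with each sign, and the lemma follows.
\end{proof}

\subsection{Transference to the Primes}
\begin{lemma}\label{large}
We have $\E_{u\in\Omega}\bigl(\mathcal R_\vartheta(u)-\mathcal R_{\Lambda^\sharp}(u)\bigr)^2\ll2^{-k}\LL^{2t}$.
\end{lemma}
\begin{proof}
Both $\vartheta$ and $\Lambda^\sharp$ are $O(\LL)$, so the terms with $S=S'$ are again acceptable. By telescoping, $\Phi_\vartheta(S,u)-\Phi_{\Lambda^\sharp}(S,u)$ is a sum of $t$ products, each of which has one factor $\vartheta-\Lambda^\sharp$. For $S\neq S'$, Lemma \ref{forms} allows us to apply Lemma \ref{gvn}. Since $H^2/|\Omega|\ll D$, we get
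\begin{align*}
\E_{u\in\Omega}\bigl(\Phi_\vartheta-\Phi_{\Lambda^\sharp}\bigr)(S,u)\,\bigl(\Phi_\vartheta-\Phi_{\Lambda^\sharp}\bigr)(S',u)\ll D\LL^{2t+2}\exp(-k^2).
\end{align*}
This is $O(2^{-k})$, because $\log D\ll k\lambda^4=o(k^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
By Lemmas \ref{small} and \ref{medium} and Chebyshev's inequality, all but $O(U^2z^{-1/3})$ primitive $u\in\Omega$ satisfy $\mathcal R_{\Lambda_w}(u)\gg(\log z)^{-2t}$. For these $u$, Lemma \ref{model} gives
\begin{align*}
\mathcal R_{\Lambda^\sharp}(u)\gg2^{-k/4}(\log z)^{-2t}.
\end{align*}
By Lemma \ref{large}, the number of them with $\mathcal R_\vartheta(u)=0$ is $O(U^22^{-k/2}\LL^{2t+1})$. This is also $O(U^2z^{-1/3})$.
\end{proof}

\section{The Quadratic Polynomial}\label{s5}
In this section we prove Proposition \ref{quad}. We first find values of $\Nm u$ that give primes, and then find $u$ itself. Two small fixed parameters appear. We choose $\epsilon'$ first, so small that $u=U\zeta(1+O(\epsilon'))$ implies $|u-U\zeta|\leq\epsilon U$ in each instance below. We then choose $\delta\leq1/100$. Implied constants do not depend on $\delta$, but $X$ is large in terms of it.

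\subsection{Preparation}
Write $\Nm\xi_0=n_0m_0$, where $(m_0,q)=1$, and $n_0$ is composed of primes dividing $q$ and has the sign of $\Nm\zeta$. Put
\begin{align*}
M=\frac{U^2\Nm\zeta}{n_0}\asymp U^2,\qquad F(m)=\frac{ADn_0m+B}{C},\qquad a=\frac{|ADn_0|q^2}{C}.
\end{align*}
If $m\equiv m_0\ (q^2)$, then $F(m)$ is an integer congruent to $P(\xi_0)$ modulo $q/C$, and so is coprime to $q$. If $M<m\leq(1+\epsilon')M$, then $F(m)=P(X\zeta\sqrt{m/M})$ lies in $[\eta X^2,X^2/\eta]$. In particular $F(m)>2M$.

Call a prime \emph{available} if it exceeds $\LL^3$ and does not divide $BDr$. Only $O(\LL)$ primes above $\LL^3$ are not available. For a product $h$ of $O(\lambda)$ distinct available primes we define
\begin{align*}
\cA(h)=\{m\in\Z: M<hm\leq(1+\epsilon')M,\ hm\equiv m_0\ (q^2),\ F(hm)\text{ is prime}\}.
\end{align*}
Every $m\in\cA(h)$ is coprime to $qB$. Indeed, a prime $p\nmid q$ that divides $m$ and $B$ would divide $F(hm)>p$.

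Let $(d,qBDh)=1$. The multiples of $d$ in $\cA(h)$ correspond to the primes in one class modulo $ahd$ that lie in an interval $\mathcal I\subset[\eta X^2,X^2/\eta]$ of length $\epsilon'aM/q^2$. This class is reduced, since $(Dhd,B)=1$. Their number is therefore
\begin{align}\label{level}
\frac{W_h}{\varphi(d)}+O\bigl(\mathcal E(ahd)\bigr),\qquad W_h=\frac1{\varphi(ah)}\int_{\mathcal I}\frac{dy}{\log y}\asymp\frac{M}{h\LL}.
\end{align}
Here we used that $\sum_{p\mid Dh}1/p\ll1$. For the same reason, if $gh\leq X^{3/2}$, then \eqref{pairs} gives the bound that we use for switching:
\begin{align}\label{switch}
\#\{\ell: g\ell\in\cA(h)\}\ll\frac{M}{h\varphi(g)\LL^2}\prod_{p\mid B}\Bigl(1+\frac1p\Bigr).
\end{align}
Finally, by a trivial count,
\begin{align}\label{common}
\#\{m\in\cA(h):(m,h)>1\}\ll\frac{\lambda M}{h\LL^3}.
\end{align}

\subsection{The Irreducible Case}
Assume that $K$ is a field.

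\subsubsection*{Step 1 - Auxiliary Prime Ideals}
Let $I_q$ be the group of fractional ideals coprime to $q$. The quotient of $I_q\times(K_\R^\times/\R_{>0})$ by the pairs $((\theta),\theta)$, with $\theta\equiv1$ multiplicatively modulo $q$, is a compact group. By Hecke's theorem the prime ideals are equidistributed in it, see \cite[Chapter XV]{lang}. We cover this group by a fixed number $J$ of small nonempty open sets. Each contains $\gg\LL^4/\lambda$ prime ideals of degree one with norm in $(\LL^3,\LL^4]$. So we can pick one from each set, say $\mathfrak p_1,\dots,\mathfrak p_J$, such that their norms are distinct available primes. If the open sets are small enough, every $\mathfrak c\in I_q$ can be written as
\begin{align}\label{cover}
\mathfrak c=\mathfrak p_j\cdot(\theta),\qquad\theta\equiv1\ (q),\qquad\overline\theta/\theta=1+O(\epsilon')
\end{align}
for some $j$. We set $h=\prod_j\Nm\mathfrak p_j\leq\LL^{4J}$.

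\subsubsection*{Step 2 - Sieving and Switching}
\begin{lemma}\label{half}
There are $\gg_\delta M/(h\LL^{3/2})$ elements of $\cA(h)$ that are coprime to $h$ and have only split prime factors.
\end{lemma}
\begin{proof}
Let $\mathfrak S_\pm$ be the product of $1+1/p$ over the $p\mid B$ with $\chi(p)=\pm1$. We sift $\cA(h)$ by the inert primes $p\nmid qB$ up to $y=X^{1-2\delta}$, with level $X^{1-\delta}$. None of them divides $Dh$, so \eqref{level} applies with $\rho(p)=1/(p-1)$. The hypothesis of Lemma \ref{sieve}.ii holds uniformly in $B$, as omitting primes only decreases the product. Furthermore $V(y)\gg\mathfrak S_-\LL^{-1/2}$.

We have $ahd\leq X^{1-\delta/2}$ and $M/h\geq X^2\exp(-\lambda^{17})$. By Lemma \ref{bv}, the remainders with $r\nmid ahd$ are negligible. If $r\mid ahd$, then $d$ is a multiple of $r'=r/(r,ah)$, and $r'\gg r\geq\LL^{10}$ because $(r,Dh)=1$. For these $d$ the trivial bound $R_d\ll M/(h\varphi(d))$ gives a total of $O(M/(h\LL^2))$. Hence
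\begin{align}\label{lower}
\mathcal S(\cA(h),y)\gg\delta^{1/2}\,\frac{\mathfrak S_-M}{h\LL^{3/2}}.
\end{align}

The integer $|m_0|$ is the norm of an ideal coprime to $q$, and $m_0<0$ can only occur if $K$ is real, in which case $\chi(-1)=1$. So $\chi(m_0)=1$. The conductor of $\chi$ divides $q^2$ and $\chi(h)=1$, so $\chi(m)=1$ for all $m\in\cA(h)$. Thus $m$ has an even number of inert prime factors, counted with multiplicity. As $m\leq X^2$, an element counted in \eqref{lower} either has none or is of the form
\begin{align*}
m=g\ell_1\ell_2,\qquad y<\ell_1\leq X,\qquad g\leq X^{4\delta},
\end{align*}
with $g$ composed of split primes that do not divide $B$. We have $\sum1/\ell_1\ll\delta$ and
\begin{align*}
\sum_g\frac1{\varphi(g)}\ll\prod_{\substack{p\leq X^{4\delta},\ p\nmid B\\\chi(p)=1}}\Bigl(1+\frac1p\Bigr)\ll\frac{(\delta\LL)^{1/2}}{\mathfrak S_+}.
\end{align*}
By \eqref{switch}, applied with $g\ell_1$ in place of $g$, the number of elements of the second kind is
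\begin{align*}
\ll\frac{\mathfrak S_+\mathfrak S_-M}{h\LL^2}\cdot\delta\cdot\frac{(\delta\LL)^{1/2}}{\mathfrak S_+}=\delta^{3/2}\,\frac{\mathfrak S_-M}{h\LL^{3/2}}.
\end{align*}
For small $\delta$ this is less than half of \eqref{lower}. An appeal to \eqref{common} completes the proof.
\end{proof}

\subsubsection*{Step 3 - From Norms to Points}
\begin{lemma}\label{lift}
For each $m$ as in Lemma \ref{half} there is a primitive $u\in\Omega$ with $\Nm u=n_0hm$.
\end{lemma}
\begin{proof}
Consider the conic $\Nm v=n_0hm$. It has the real point $U\zeta\sqrt{hm/M}$. For $p\mid q$, the number $hm/m_0\in1+q^2\Z_p$ has a square root in $1+q\Z_p$, since $4\mid q$. This gives the $p$-adic point $\xi_0\sqrt{hm/m_0}$. A prime $p\nmid q$ is either split, or is inert and does not divide $n_0hm$. In both cases there is a $p$-adic point.

By the Hasse--Minkowski theorem and weak approximation on conics, there is $v\in K$ with
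\begin{align*}
\Nm v=n_0hm,\qquad v/\xi_0\equiv1\ (q),\qquad v=U\zeta(1+O(\epsilon')).
\end{align*}
It remains to make $v$ integral and primitive. Let $\mathfrak q$ be the part of $(\xi_0)$ that lies above the primes dividing $q$. Then $(v)=\mathfrak q\mathfrak b$ with $\mathfrak b\in I_q$ of norm $hm$. Choosing one prime ideal above each $p\mid m$, we obtain an integral ideal $\mathfrak m$ of norm $m$ that is coprime to its conjugate. The ideal $\mathfrak a=\mathfrak m\,\overline{\mathfrak p}_1\cdots\overline{\mathfrak p}_J$ has the same norm as $\mathfrak b$. Comparing prime factorisations shows that $\mathfrak a/\mathfrak b=\overline{\mathfrak c}/\mathfrak c$ for some $\mathfrak c\in I_q$.

Write $\mathfrak c$ as in \eqref{cover} and put $u=v\overline\theta/\theta$. Then $u$ shares the three displayed properties of $v$, and
\begin{align*}
(u)=\mathfrak q\,\mathfrak m\,\mathfrak p_j\prod_{i\neq j}\overline{\mathfrak p}_i .
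\end{align*}
So $u$ is integral and lies in $\Omega$. It is primitive because $(m,h)=1$.
\end{proof}

Distinct $m$ give distinct $u$. Since $h\leq\LL^{4J}$, Proposition \ref{quad} follows if $K$ is a field.

\subsection{The Reducible Case}
Now let $\OO=\Z\times\Z$. Write $\zeta=(\zeta_1,\zeta_2)$ and $\xi_0=(n_1c_1,n_2c_2)$, where $(c_i,q)=1$, and $n_i$ is composed of primes dividing $q$ and has the sign of $\zeta_i$. With $U_i=U\zeta_i/n_i\asymp U$ we have $n_0=n_1n_2$, $m_0=c_1c_2$, and $M=U_1U_2$.

Suppose that $m\in\cA(h)$ and that
\begin{align}\label{fact}
hm=m_1m_2,\qquad(m_1,m_2)=1,\qquad m_1\equiv c_1\ (q),\qquad m_1=U_1(1+O(\epsilon')).
\end{align}
Then $m_2\equiv c_2\ (q)$ and $m_2=U_2(1+O(\epsilon'))$. So $u=(n_1m_1,n_2m_2)$ is a primitive element of $\Omega$ with norm $n_0hm$, and is counted in Proposition \ref{quad}. To arrange \eqref{fact} we use integers $h$ with very well spread divisors.

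\begin{lemma}\label{dense}
There is a set $\mathcal H$ of integers $h=X^{1-3\delta/2+o(1)}$, each a product of $O(\lambda)$ distinct available primes, with the following properties.
\begin{enumerate}[i.]
\item If $h\in\mathcal H$ and $X^{1/4}\leq T\leq X^{1-2\delta}$, then $h$ has a divisor of size $T(1+O(\epsilon'))$ in each reduced class modulo $q$.
\item We have $\sum_{h\in\mathcal H}1/h\geq\exp(-O(\lambda^2))$.
\item Every positive integer up to $X^2$ has at most $\exp(O(\lambda^2))$ divisors in $\mathcal H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cover $(\LL^3,\LL^{14}]$ by $O(\lambda)$ consecutive intervals $(y,(1+\epsilon')y]$. For each interval and each reduced class modulo $q$, the prime number theorem in progressions provides an available prime lying in both. Let $h_0$ be the product of these primes, so that $\log h_0\ll\lambda^2$.

Let $I$ be the largest integer for which $\tau=(1-3\delta/2)\LL/(2^I-1)$ is at least $4\lambda$. Then $I\leq2\lambda$ and $\tau\leq9\lambda$. We let $\mathcal H$ consist of all products $h_0p_1\cdots p_I$ with available primes $p_i\nmid h_0$ such that
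\begin{align*}
2^{i-1}\tau-1<\log p_i\leq2^{i-1}\tau .
\end{align*}
These products have the stated size. For each $i$ the sum of $1/p_i$ is $\gg1/\LL$, which gives ii. An integer up to $X^2$ has at most $3\LL$ prime factors, and hence at most $(3\LL)^I$ divisors in $\mathcal H$. This is iii.

For i.\ put $j=\lfloor(\log T-3\lambda)/\tau\rfloor$, so that $0\leq j<2^I$. The binary digits of $j$ select a divisor $d$ of $p_1\cdots p_I$ with $j\tau-I\leq\log d\leq j\tau$. Thus $\LL^3\leq T/d\leq\LL^{14}$. We multiply $d$ by a prime factor of $h_0$ of size $(T/d)(1+O(\epsilon'))$ in the appropriate class.
\end{proof}

Call $m\in\cA(h)$ \emph{good} if $(m,h)=1$ and $m$ has a divisor $d$ with
\begin{align*}
X^{2\delta}<d\leq X^{2/3},\qquad(d,m/d)=1 .
\end{align*}
If $h\in\mathcal H$ and $m$ is good, then \eqref{fact} holds. Indeed, we apply Lemma \ref{dense}.i with $T=U_1/d$ and the class $c_1/d$, and let $m_1$ be $d$ times the resulting divisor of $h$.

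\begin{lemma}\label{bad}
For $h\in\mathcal H$, the number of $m\in\cA(h)$ that are not good is $O(\delta M/(h\LL))$.
\end{lemma}
\begin{proof}
We have $X<m\leq X^{1+2\delta}$. By \eqref{common} we may assume that $(m,h)=1$. We also discard the $O(MX^{-1/5}/h)$ integers that are divisible by a proper prime power exceeding $X^{1/2}$.

If all prime powers exactly dividing $m$ are at most $X^{1/2}$, we multiply them one at a time until the product exceeds $X^{2\delta}$. This shows that $m$ is good. Otherwise $m=g\ell$ with $\ell>X^{1/2}$, $\ell\nmid g$, and $g\leq X^{1/2+2\delta}$. Such an $m$ is good unless $g\leq X^{2\delta}$. By \eqref{switch}, the number of remaining elements is
\begin{align*}
\ll\frac{M}{h\LL^2}\prod_{p\mid B}\Bigl(1+\frac1p\Bigr)\sum_{\substack{g\leq X^{2\delta}\\(g,B)=1}}\frac1{\varphi(g)}\ll\frac{\delta M}{h\LL}.
\end{align*}
\end{proof}

The moduli $ah$, for $h\in\mathcal H$, are distinct, at most $X^{1-\delta}$, and not divisible by $r$. So \eqref{level} with $d=1$, Lemma \ref{bv}, and Lemma \ref{dense}.ii give
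\begin{align*}
\sum_{h\in\mathcal H}|\cA(h)|\gg\frac M\LL\sum_{h\in\mathcal H}\frac1h .
\end{align*}
If $\delta$ is small, then by Lemma \ref{bad} at least half of these pairs $(h,m)$ have $m$ good. By parts ii.\ and iii.\ of Lemma \ref{dense}, they give at least $M\exp(-O(\lambda^2))$ distinct products $hm$, and hence as many distinct $u$. Proposition \ref{quad} is now proved in both cases. \qed

\section{Conclusion}\label{s6}
\begin{proof}[Proof of Theorem \ref{unif}]
Since $z^{-1/3}=o(\exp(-\lambda^3))$, Propositions \ref{lin} and \ref{quad} leave at least $\frac12U^2\exp(-\lambda^3)$ elements $u\in\Omega$ that satisfy the conclusions of both. For each of them there is an $S$ such that all $L_i(\alpha_Su)$ are prime, and
\begin{align*}
P(\alpha_Su)=\frac{AD\Nm u+B}{C}
\end{align*}
is prime as well. By Lemma \ref{normal}, $\alpha_Su$ corresponds to an integer point of $[0,X]^2$. Each point arises from at most $2^k$ values of $u$. As $U^2=X^2/D$ and $k+\log D\ll\lambda^{16}$, we have found at least $X^2\exp(-\lambda^{17})$ points.
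\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By condition I.\ the form $Q$ is nondegenerate, so $P$ has a centre. If $P$ vanished there, it would be a translate of $Q$ and would factor over $\mathbb C$.

By condition III.\ and homogeneity there is $\mathbf v\in\R^2$ such that $Q$ and all $L_i^0$ are positive on $\mathbf v+[-1,2]^2$. Let $X'=X/(\|\mathbf v\|_\infty+2)$, and translate the polynomials by an integer point nearest to $X'\mathbf v$. The translates satisfy the hypotheses of Theorem \ref{unif} at scale $X'$, for some $\eta$ that does not depend on $X$. The resulting points lie in $[-X,X]^2$, and for large $X$ there are at least $X^2\exp(-(\log\log X)^{18})$ of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gold}]
We take
\begin{align*}
L_1=x,\qquad L_2=y,\qquad L_3=n-x-y,\qquad P=L_1L_2+L_2L_3+L_3L_1 .
\end{align*}
The leading form of the product is $xy(x+y)(x^2+xy+y^2)$, which has no repeated factor. The centre of $P$ is $(n/3,n/3)$, and its value there is $n^2/3\neq0$.

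For each prime $p$ we need residues $(L_1,L_2,L_3)$ with sum $n$ such that $p\nmid PL_1L_2L_3$. For $p=3$, one of $\pm(1,1,2)$ works, since $3\nmid n$. For $p\nmid3n$ we take $(n/3,n/3,n/3)$. If $p\mid n$, then $p\geq5$ and we take $(1,1,-2)$.

After translating both variables by $\lfloor n/4\rfloor$, the size conditions of Theorem \ref{unif} hold with $X=n/10$ and $\eta=1/100$. The leading forms do not depend on $n$, so that theorem gives the required primes for all large $n$.
\end{proof}

\end{document}
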